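\documentclass[11pt,oneside]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PSD}{\mathbb{S}_+}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\T}{\intercal}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Monotone Semidefinite Programs and Lov\'asz--Schrijver Proofs]{Exponential Lower Bounds for Monotone Semidefinite Programs and Lov\'asz--Schrijver Proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The known lower bounds for semidefinite relaxations of a set $S \subseteq \{0,1\}^N$ apply to relaxations of some prescribed accuracy. They do not rule out small relaxations whose integrality gap is huge but finite.

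We give an explicit $0/1$-covering problem, whose feasible points can be recognized by Gaussian elimination, for which every semidefinite relaxation of size $2^{o(N)}$ has infinite integrality gap. Thus monotone semidefinite programs of subexponential size cannot decide whether a linear system over $\mathbb{F}_2$ is solvable, whatever their coefficients. The proof rests on a lifting theorem for sums of squares that has no additive error.

As a second application, we obtain explicit unsatisfiable systems of $N$ clauses all of whose Lov\'asz--Schrijver refutations have $2^{\Omega(N)}$ lines. The refutations need not be tree-like, and they may use the semidefinite operator $N_+$ together with Chv\'atal--Gomory and split cuts.
\end{abstract}

\maketitle

\section{Introduction}

A basic task in integer programming is to enclose a set $S \subseteq \{0,1\}^N$ in a convex set $Q$ that has a small description and retains information about $S$. For covering problems, the least one can ask is that the minimum of a nonnegative cost function over $Q$ be positive whenever its minimum over $S$ is positive. Without this property the integrality gap is infinite.

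There are general ways to obtain such relaxations. Fiorini, Huynh and Weltge~\cite{FHW} turn every monotone formula $\phi$ defining $S$ into a linear extended formulation of size $O(N|\phi|)$ that implies all valid inequalities of the form $\sum_{e \in I} u_e \ge 1$. Iterating their procedure captures all inequalities of bounded pitch. Monotone circuits also give relaxations with finite gap, and so do monotone span programs over the reals~\cite{OP}. It is natural to ask how far this can go if we are given any efficient algorithm for recognizing $S$, and may use semidefinite constraints.

The existing lower bounds do not answer this question. Lee, Raghavendra and Steurer~\cite{LRS} proved the first superpolynomial bounds on the size of general semidefinite relaxations for explicit problems. Exponential bounds were obtained recently for the matching polytope~\cite{OpenAI} and, by Kothari and Lin~\cite{KL}, for constraint satisfaction problems. These results concern relaxations that separate $S$ from the infeasible points by a margin that is not too small. However, a semidefinite program of size $s$ can produce numbers as small as $2^{-2^{\Omega(s)}}$, and an additive error estimate does not see them. For linear programs, the problem of proving bounds that hold for every positive margin was posed by Oliveira and Pudl\'ak~\cite{OP} and by Hrube\v s~\cite{Hrubes}. For semidefinite programs we know of no earlier superpolynomial bound.

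In this paper we prove a bound of the largest possible form, $2^{\Omega(N)}$. The covering problem is simple to state. We fix a list of $N$ linear equations over $\mathbb{F}_2$, each with a constant number of variables, and ask for a cheapest set of equations whose deletion leaves a solvable system. For an explicit list, every semidefinite relaxation of size $2^{o(N)}$ has optimum \emph{exactly zero} for some $0/1$ cost vector whose integer optimum is positive (Theorem~\ref{thmCovering}).

Our main tool is Theorem~\ref{thmMain}. It says that every positive semidefinite matrix-valued function of moderately exponential order becomes an exact sum of squares of low degree, once we reweight its domain slightly and average out all but a constant fraction of its variables. No assumption is made on norms or condition numbers.

Since this statement is exact, it can be applied along a derivation of any depth without loss. We use this to prove an exponential lower bound on the length of proofs in the system of Lov\'asz and Schrijver~\cite{LS} (Theorem~\ref{thmLS}). Such bounds were known for Chv\'atal--Gomory cuts~\cite{Pudlak97}, for their combination with lift-and-project cuts~\cite{Dash}, and for tree-like Lov\'asz--Schrijver proofs~\cite{PS}. To our knowledge, no superpolynomial bound was known for unrestricted Lov\'asz--Schrijver refutations of clauses, a question that goes back to Pudl\'ak~\cite{Pudlak99}; see also~\cite{OP}.

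Section~\ref{secSetting} describes the relaxations and the covering problem, and Section~\ref{secMargin} explains what we measure. The lifting theorem is proved in Section~\ref{secMain}. Its applications follow in Section~\ref{secApps}.

Readers who know the literature on lifting will recognize several ingredients. Pointer restrictions, and the idea of replacing a semidefinite factor by a square root of low degree, are as in~\cite{LRS}. We claim no novelty for the estimate of this kind in Lemma~\ref{lemRoot}; as we understand it, related estimates underlie~\cite{OpenAI,KL}. The dimension count in Lemma~\ref{lemDimension} is in the spirit of Smolensky~\cite{Smolensky} and of Pitassi and Robere~\cite{PR}. The weights in Lemma~\ref{lemWeights} are modeled on Maronna's scatter estimators~\cite{Maronna} and Forster's transform~\cite{Forster}. Discarding a few inputs at each line of a proof follows Garg, G\"o\"os, Kamath and Sokolov~\cite{GGKS}, and the hard function is of the type studied in~\cite{GKRS}. The main new step is the multiplicative approximation in Proposition~\ref{propSandwich}, which allows an additive error to be absorbed exactly.

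\section{Description of the setting}
\label{secSetting}

Let $\PSD^d$ denote the cone of real positive semidefinite $d \times d$ matrices.

\begin{defn}
A \emph{semidefinite relaxation of size $d$} of $S \subseteq \{0,1\}^N$ is a set $Q$ with $S \subseteq Q \subseteq [0,1]^N$ and $Q = \pi(\PSD^d \cap \mathcal{L})$, where $\mathcal{L}$ is an affine subspace and $\pi$ is an affine map.
\end{defn}

Linear extended formulations correspond to diagonal matrices. All coefficients may be arbitrary real numbers.

Let $\Omega_{n,L} := \{\pm 1\}^{[n] \times [L]}$. We view a point $x \in \Omega_{n,L}$ as a table with $n$ rows. A \emph{pointer} $y \in [L]^n$ selects one entry in each row, which gives $x_y := (x_{i,y_i})_{i \in [n]} \in \{\pm1\}^n$. The sets $\{x : x_y = z\}$ are the \emph{fibers} of $y$. For a scalar or matrix-valued function $F$ on $\Omega_{n,L}$, we put
\[
    F_y(z) := \E[F(x) \mid x_y = z].
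\]
Expectations are taken with respect to the uniform distribution unless stated otherwise. Pointers can be composed. Indeed, $\Omega_{n,LL'}$ can be identified with $\Omega_{nL,L'}$, and a pointer for the latter maps it onto $\{\pm1\}^{nL} = \Omega_{n,L}$.

We write equations over $\mathbb{F}_2$ multiplicatively. Consider an inconsistent \emph{base system}
\begin{equation}
    \label{eqBase}
    z_C := \prod_{i \in C} z_i = b_C \qquad (C \in \mathcal{C})
\end{equation}
in variables $z \in \{\pm1\}^n$, where each $C$ has $k$ elements and $b_C \in \{\pm 1\}$. Its \emph{$L$-lift} consists of the $N := |\mathcal{C}| L^k$ equations
\[
    \prod_{i \in C} x_{i,l_i} = b_C \qquad (C \in \mathcal{C},\ l \in [L]^C).
\]
Every pointer $y$ selects a copy $I_y$ of the base system inside the lift. We define
\begin{equation}
    \label{eqS}
    S := \{u \in \{0,1\}^N : \text{the equations $e$ with $u_e = 0$ have a common solution}\}.
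\end{equation}
Membership in $S$ is decided by Gaussian elimination. Writing $u(I) := \sum_{e \in I} u_e$, we see that $S$ is the solution set of the $0/1$-covering problem with one constraint $u(I) \ge 1$ for each inconsistent subsystem $I$.

\section{Measuring the strength: Margin and degree}
\label{secMargin}

The \emph{margin} of a relaxation $Q$ of $S$ is the infimum of $u(I)$ over all $u \in Q$ and all inconsistent $I$. The relaxations of~\cite{FHW} have margin at least $1$. If $Q$ has margin $\mu$, then its integrality gap is at least $1/\mu$.

We call $Q$ \emph{monotone} if $u \in Q$ and $u \le u' \le \one$ imply $u' \in Q$. If a monotone $Q$ has a point with $u(I) = 0$, then it contains the $0/1$-point $\one - \one_I$, which is not in $S$. A \emph{monotone semidefinite program for $S$} is a monotone relaxation with $Q \cap \{0,1\}^N = S$. Monotonicity matters here, since encoding Gaussian elimination gate by gate gives a polynomial-size linear relaxation with the correct integer points.

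Every function on a cube $\{\pm1\}^m$ is a multilinear polynomial $F(z) = \sum_T \widehat F(T) z_T$, and \emph{degree} refers to this expansion. A matrix-valued function is a \emph{sum of squares of degree $j$} if it equals $RR^\T$ for a matrix $R$, with any number of columns, whose entries have degree at most $j$. Degree bounds need not be integers. We use the following result for our base systems.

\begin{thm}[Grigoriev~\cite{Grigoriev}, Schoenebeck~\cite{Schoenebeck}]
\label{thmBase}
There are constants $k$ and $\gamma > 0$ such that, for infinitely many $n$, one can construct in polynomial time an inconsistent system~\eqref{eqBase} with $\Theta(n)$ equations that has the following property. There is a linear functional $\pE$ on the real functions on $\{\pm1\}^n$ with $\pE[1] = 1$ and $|\pE[z_T]| \le 1$ for all $T$, such that
\[
    \pE[g^2] \ge 0 \quad \text{and} \quad \pE[g \cdot (z_C - b_C)] = 0 \qquad \text{for all } C \in \mathcal{C} \text{ and } \deg g \le \gamma n.
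\]
For every $\delta > 0$ and large $n$, there also exist systems with this property, with $k = 3$, $\Theta(n)$ equations and $\gamma = \gamma(\delta)$, in which no assignment satisfies more than a fraction $1/2 + \delta$ of the equations.
\end{thm}

The explicit systems are Tseitin systems on expander graphs. The others are random.

Below, $\|\cdot\|$ is the Frobenius norm, $\|\cdot\|_{\mathrm{op}}$ is the operator norm, and $M^+$ is the pseudoinverse of $M$. We write $\binom{m}{\le j}$ for the number of subsets of $[m]$ of size at most $j$. It is at most $(em/j)^j$ for $0 < j \le m$.

\section{Main results}
\label{secMain}

We apply three pointers in succession. The first turns an arbitrary semidefinite function into a semidefinite polynomial of low degree. The second places this polynomial between two multiples of a sum of squares. The third makes it a sum of squares. All three steps use the next lemma, which removes terms of high degree exactly.

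\begin{lem}
\label{lemDimension}
Let $\Phi$ be a space of functions $\Omega_{n,L} \to \R^m$ of dimension at most $d$, let $q : \Omega_{n,L} \to \R^m$ satisfy $|q(x)| \le 1$ for all $x$, and let $j \ge 0$. There are functions $e^y : \Omega_{n,L} \to \R^m$, one for each pointer $y$, such that $\bigl((q - e^y)^\T \varphi\bigr)_y$ has degree at most $j$ for all $\varphi \in \Phi$, and
\[
    \E_y \E_x |e^y(x)|^2 \le 2^n d L^{-j}.
\]
\end{lem}
\begin{proof}
Write $x_{y,T} := \prod_{i \in T} x_{i,y_i}$. Let $e^y$ be the orthogonal projection of $q$ onto the space $U_y$ spanned by the functions $x_{y,T}\varphi$ with $|T| > j$ and $\varphi \in \Phi$. The first assertion holds because the coefficient of $z_T$ in $F_y$ is $\E[x_{y,T}F]$.

Let $U$ be spanned by the functions $x_{y,T}\varphi$ for \emph{all} pointers $y$, all $|T| < n-j$ and all $\varphi \in \Phi$. Then $\dim U \le 2^n L^{n-j} d$. Multiplication by $\chi_y := x_{y,[n]}$ is an isometry that maps $U_y$ into $U$. Hence the norm of $e^y$ is at most that of the projection of $\chi_y q$ onto $U$. Let $(g_a)$ be an orthonormal basis of $U$. The functions $\chi_y$ are orthonormal, so Bessel's inequality gives
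\[
    \sum_y \E|e^y|^2 \le \sum_a \sum_y \bigl(\E[\chi_y \, g_a^\T q]\bigr)^2 \le \sum_a \E[(g_a^\T q)^2] \le \dim U.
\]
Now divide by the number $L^n$ of pointers.
\end{proof}

The correction $e^y$ is small on average, but it could still change the sign of a conditional expectation that is carried by very few points. The following reweighting prevents this in all directions at once.

\begin{lem}
\label{lemWeights}
Let $A : \{\pm1\}^m \to \PSD^d$ and $K > 0$. There is a function $\omega : \{\pm1\}^m \to [0,1]$ with $\E[1-\omega] \le d/K$ such that, for every $n$, every subcube $F$ of codimension $n$ and every $v \in \R^d$, the function $f := \omega \, v^\T A v$ satisfies
\[
    \E_F[f^2] \le 32 \cdot 4^n K^2 \, (\E_F[f])^2.
\]
\end{lem}
\begin{proof}
Fix $\tau > 0$. Given $\omega$ and $R \subseteq [m]$, put
\[
    B_R(x) := \tau I + \E[\omega A \mid x_R], \qquad \lambda_R(x) := \tr\bigl(B_R(x)^{-1}A(x)\bigr), \qquad \lambda := \E_R[\lambda_R],
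\]
where $R$ is a uniformly random subset. By Brouwer's theorem, the continuous map $\omega \mapsto (1 + \lambda/K)^{-1}$ has a fixed point with values in $[0,1]$. It satisfies $\omega\lambda = K(1-\omega) \le K$. Since $\E_x[\omega \lambda_R] \le d$ for every $R$, we obtain $\E[1-\omega] \le d/K$.

Let $J$ be the set of coordinates fixed by $F$, and let $g_R := v^\T B_R v$. From $A \preceq \lambda_R B_R$ we get $f \le \omega\lambda_R \, g_R$. Split $[m] \setminus J$ uniformly at random into two parts, and add $J$ to both to obtain $R$ and $R'$. Each of these is a uniformly random set conditioned on containing $J$. So for every $x$, both $\omega(x)\lambda_R(x)$ and $\omega(x)\lambda_{R'}(x)$ have expectation at most $2^n K$. With probability at least $1/2$, both are at most $4 \cdot 2^n K$. Therefore
\[
    f(x)^2 \le 32 \cdot 4^n K^2 \; \E_{R,R'}[g_R(x) g_{R'}(x)].
\]
On $F$, the functions $g_R$ and $g_{R'}$ depend on disjoint sets of coordinates, so $\E_F[g_R g_{R'}] = (\E_F[f] + \tau|v|^2)^2$. Let $\tau \to 0$ along a sequence for which $\omega$ converges.
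\end{proof}

\begin{prop}
\label{propPolynomial}
Let $A : \Omega_{n,L} \to \PSD^d$ and $0 < \eta \le 1$, and suppose that $L^j \ge 2^7 \cdot 16^n d^4 \eta^{-2}$. Then there are a pointer $y$ and a real function $w$ with $\E|w-1| \le \eta$ such that $(wA)_y$ has degree at most $j$ and takes values in $\PSD^d$.
\end{prop}
\begin{proof}
Take $\omega$ from Lemma~\ref{lemWeights} with $K := 2d/\eta$. Apply Lemma~\ref{lemDimension} to $q = 1$ and the span of the entries of $\omega A$. Choose $y$ such that $e := e^y$ satisfies $\E[e^2] \le 2^n d^2 L^{-j}$, and put $w := (1-e)\omega$. Then $(wA)_y$ has degree at most $j$, and $\E|w-1| \le \E[1-\omega] + \E|e| \le \eta$.

Let $F$ be a fiber of $y$, and let $f := \omega\, v^\T A v$. Since $\E_F[e^2] \le 4^n d^2 L^{-j}$, we have
\[
    (\E_F[ef])^2 \le 4^n d^2 L^{-j} \cdot 32 \cdot 4^n K^2 (\E_F[f])^2 \le (\E_F[f])^2.
\]
Hence $\E_F[w\, v^\T A v] = \E_F[f] - \E_F[ef] \ge 0$.
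\end{proof}

We come to the second step. Its conclusion is relative to $A_y(z)$, so it controls all eigenvalues, however small, as well as the kernel.

\begin{prop}
\label{propSandwich}
Let $A : \Omega_{n,L} \to \PSD^d$ have degree at most $i$. Put $D := \binom{nL}{\le i}$ and $r := d\binom{n}{\le j}$, and suppose that $L^j \ge 4 \cdot 8^n d^2 D^4$. Then there are a pointer $y$ and a $d \times r$ matrix $P(z)$ of degree at most $j$ such that
\[
    P(z)P(z)^\T \preceq A_y(z) \preceq 16 r^2 D^3 \, P(z)P(z)^\T \qquad \text{for all } z \in \{\pm1\}^n.
\]
\end{prop}
\begin{proof}
Let $V(x) := A(x)^{1/2}$. We first construct bounded test matrices that do not depend on the pointer.

Fix $\zeta \in \{\pm1\}^n$, and let $b$ be the table whose $h$-th row is constantly $\zeta_h$, for all $h$. Thus $b_y = \zeta$ for every $y$. For a set $T$ of positions, let $b^T$ arise from $b$ by flipping the entries in $T$. Let $\Delta(x)$ be the set of positions in which $x$ and $b$ differ. M\"obius inversion for polynomials of degree at most $i$ gives
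\[
    A(x) = \sum_{\substack{T' \subseteq \Delta(x) \\ |T'| \le i}} \ \sum_{T \subseteq T'} (-1)^{|T' \setminus T|} A(b^T) \ \preceq\ D \sum_{\substack{T \subseteq \Delta(x) \\ |T| \le i}} A(b^T).
\]
Let $U(x)$ be the $Dd \times d$ matrix with one block for each $T$ of size at most $i$, equal to $V(b^T)$ if $T \subseteq \Delta(x)$ and to zero otherwise. We have shown $V^\T V \preceq D\, U^\T U$. Hence $G^\zeta := VU^+$ satisfies $V = G^\zeta U$ and $\|G^\zeta\|_{\mathrm{op}} \le \sqrt D$. Moreover, the block of $G^\zeta(x)$ indexed by $T$ vanishes unless $T \subseteq \Delta(x)$.

Let $y$ be any pointer, and write $N_z(v) := v^\T A_y(z) v$ and $Y^\zeta := ((G^\zeta)^\T V)_y$. We claim that
\begin{equation}
    \label{eqTests}
    |Y^\zeta(z)v| \le \sqrt{D N_z(v)} \quad \text{for all } z, \qquad |Y^\zeta(\zeta)v| \ge \sqrt{N_\zeta(v)}/D.
\end{equation}
The first inequality follows from the bound on $G^\zeta$. For the second, let $U^y$ have block $V(b^T)$ if $T$ avoids the positions selected by $y$, and zero otherwise. On the fiber $x_y = \zeta$ we have $V(x) = G^\zeta(x)U^y$, so $N_\zeta(v) = (U^y v)^\T Y^\zeta(\zeta) v$. A nonnegative polynomial $g$ of degree at most $i$ on this fiber satisfies $\max g \le D\,\E[g]$, because none of its coefficients exceeds $\E[g]$ in absolute value. The points $b^T$ occurring in $U^y$ lie in the fiber. Thus $|U^y v|^2 \le D^2 N_\zeta(v)$, and the claim follows.

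Next we make the matrices $Y^\zeta$ polynomials of low degree. Apply Lemma~\ref{lemDimension} to the space $\{x \mapsto V(x)v : v \in \R^d\}$ and to each of the $Dd$ columns of each $G^\zeta/\sqrt D$. We obtain a single pointer $y$ and matrix-valued functions $E^\zeta$ with $\sum_\zeta \E\|E^\zeta\|^2 \le 4^n d^2 D^2 L^{-j}$, such that $Z^\zeta := ((G^\zeta - E^\zeta)^\T V)_y$ has degree at most $j$. On each fiber, the mean of $\|E^\zeta\|^2$ is at most $8^n d^2 D^2 L^{-j} \le 1/(4D^2)$. By Cauchy--Schwarz and~\eqref{eqTests},
\begin{equation}
    \label{eqSections}
    |Z^\zeta(z)v| \le 2\sqrt{D N_z(v)} \quad \text{for all } z, \qquad |Z^\zeta(\zeta)v| \ge \sqrt{N_\zeta(v)}/(2D).
\end{equation}

Finally we combine the different $\zeta$, without paying for their number. For a polynomial $p : \{\pm1\}^n \to \R^d$ of degree at most $j$, let $\nu(p)$ be the least $t \in [0,\infty]$ such that $|v^\T p(z)| \le t\sqrt{N_z(v)}$ for all $z$ and $v$. The polynomials with $\nu(p) < \infty$ form a normed space of dimension at most $r$. Choose a basis $(p_a)$ of unit vectors that maximizes the absolute value of the determinant. By Cramer's rule, the coordinates of every $p$ in this basis are at most $\nu(p)$ in absolute value. Hence $H := \sum_a p_a p_a^\T$ satisfies
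\[
    H \preceq r A_y \qquad \text{and} \qquad pp^\T \preceq r\,\nu(p)^2 H \quad \text{whenever } \nu(p) < \infty.
\]
Given $\zeta$ and $v$ with $N_\zeta(v) > 0$, let $\xi$ be the unit vector in the direction of $Z^\zeta(\zeta)v$, and put $p := (Z^\zeta)^\T\xi$. By~\eqref{eqSections}, we have $\nu(p)^2 \le 4D$ and $(v^\T p(\zeta))^2 \ge N_\zeta(v)/(4D^2)$. Therefore $A_y \preceq 16rD^3 H$. Take the vectors $p_a/\sqrt r$ as the columns of $P$, adding zero columns if necessary.
\end{proof}

For the third step we need square roots whose coefficients decay quickly.

\begin{lem}
\label{lemRoot}
Let $\Gamma : \Omega_{n,L} \to \PSD^d$. For every pointer $y$ there is a matrix-valued function $\Psi^y$ on $\{\pm1\}^n$ with $\Gamma_y = (\Psi^y)^\T\Psi^y$, such that
\[
    \E_y \sum_{T \subseteq [n]} L^{|T|/2} \|\widehat{\Psi^y}(T)\|^2 \le \bigl(2^n d \, \E\|\Gamma\|^2\bigr)^{1/2}.
\]
\end{lem}
\begin{proof}
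Put $\lambda := \sqrt L$ and $J(z) := (1, z/\sqrt\lambda)^\T$ for $z \in \{\pm1\}$. We first treat a single row. Let $B$ be a semidefinite function on $\{\pm1\}^L$ with mean $B_0$, and let $l \in [L]$. Write $\E[B \mid x_l = z] = B_0 + z\Delta_l$, and let $X + zY$ be the semidefinite square root of this matrix. Then
\[
    B_0 = X^2 + Y^2, \qquad \Delta_l = XY + YX, \qquad -X \preceq Y \preceq X.
\]
Let $W := (X \ \ \sqrt\lambda\, Y)$ and $G_l := W^\T W$. Then $(J(z) \otimes I)^\T G_l (J(z) \otimes I) = \E[B \mid x_l = z]$.

Since $X$ and $YXY$ are semidefinite, $\|\Delta_l\|^2 = 2\tr(X^2Y^2) + 2\tr(XYXY) \ge 2\tr(X^2Y^2)$. In an eigenbasis of $Y$ we have $|(\Delta_l)_{aa}| = 2|Y_{aa}|X_{aa} \ge 2Y_{aa}^2$, so $\|\Delta_l\|^2 \ge 4\tr Y^4$. Consequently,
\begin{align*}
    \|G_l\|^2 = \|B_0 + (\lambda-1)Y^2\|^2
    &\le \|B_0\|^2 + \bigl(\tfrac32(\lambda-1) + \tfrac14(\lambda-1)^2\bigr)\|\Delta_l\|^2 \\
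    &\le \|B_0\|^2 + L\|\Delta_l\|^2.
\end{align*}
By Parseval's identity, $\E_l\|G_l\|^2 \le \|B_0\|^2 + \sum_l \|\Delta_l\|^2 \le \E\|B\|^2$.

Now process the rows in order, starting from $\Gamma$. At step $h$, apply this construction with $l = y_h$ to the current matrix as a function of row $h$, separately for each value of the later rows. The order of the matrix doubles, and its expected squared norm does not increase. We end with a semidefinite matrix $G$ of order $2^n d$, depending only on $y$, such that $\E_y\|G\|^2 \le \E\|\Gamma\|^2$. By linearity of conditional expectation,
\[
    \Gamma_y(z) = \mathbf{J}(z)^\T G\, \mathbf{J}(z), \qquad \text{where } \mathbf{J}(z) := J(z_n) \otimes \dots \otimes J(z_1) \otimes I.
\]
Put $\Psi^y := G^{1/2}\mathbf{J}$. Then $\sum_T \lambda^{|T|}\|\widehat{\Psi^y}(T)\|^2 = \tr G \le (2^n d)^{1/2}\|G\|$, and we take the expectation over $y$.
\end{proof}

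\begin{prop}
\label{propExact}
Let $A : \Omega_{n,L} \to \PSD^d$, and let $P$ be a $d \times r$ matrix of degree at most $i$ with $PP^\T \preceq A \preceq M PP^\T$, where $M \ge 1$. Put $\rho := r\binom{nL}{\le i}$, let $0 < \eta \le 1$, and suppose that $L^{j/4} \ge 9 \cdot 8^n M^2\rho^2/\eta$. Then there are a pointer $y$ and a real function $w$ with $\E|w-1| \le \eta$ such that $(wA)_y$ is a sum of squares of degree $i + 2j$.
\end{prop}
\begin{proof}
At every point, $A$ and $P$ have the same range. Hence $B := P^+A(P^+)^\T + I - P^+P$ satisfies $A = PBP^\T$ and $I \preceq B \preceq MI$. Let $\chi(x)$ be the vector of all monomials of degree at most $i$, and put
\[
    \Theta := \chi\chi^\T \otimes B, \qquad \Gamma := \chi\chi^\T \otimes (B-I).
\]
These are semidefinite matrices of order $\rho$ and norm at most $M\rho$. Apply Lemma~\ref{lemRoot} to $\Gamma$, and Lemma~\ref{lemDimension} to $q = 1$ and the span of the entries of $\Theta$. Put $\beta := 3 \cdot 2^n M^2\rho^2$. By Markov's inequality there is a pointer $y$ such that $\Psi := \Psi^y$ and $e := e^y$ satisfy
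\[
    \sum_T L^{|T|/2}\|\widehat\Psi(T)\|^2 \le \beta, \qquad \E[e^2] \le \beta L^{-j}.
\]
Let $w := 1-e$, so that $\E|w-1| \le \eta$. Let $\Psi_0$ be the part of $\Psi$ of degree at most $j$. At every $z$, the matrices $\Psi$ and $\Psi_0$ have norm at most $(2^n\beta)^{1/2}$, and their difference has norm at most $(2^n\beta)^{1/2}L^{-j/4}$. Also $\|(e\Theta)_y(z)\| \le M\rho\,(2^n\beta)^{1/2}L^{-j/2}$. It follows that
\begin{equation}
    \label{eqError}
    \|\Gamma_y - \Psi_0^\T\Psi_0 - (e\Theta)_y\| \le 3 \cdot 2^n\beta L^{-j/4} \le 2^{-n} \qquad \text{at every } z.
\end{equation}

Let a prime denote restriction to the indices whose monomial avoids the positions selected by $y$. We have $(\chi'\chi'^\T)_y = I$, and therefore
\[
    (w\Theta')_y = I + \Gamma'_y - (e\Theta')_y = \Psi_0'^\T\Psi_0' + I + \Xi,
\]
where $\Xi$ is symmetric and $\|\Xi(z)\| \le 2^{-n}$ by~\eqref{eqError}. The left-hand side has degree at most $j$, so $\Xi$ has degree at most $2j$. With $\theta := 1/\binom{n}{\le 2j} \ge 2^{-n}$, we can write
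\[
    I + \Xi(z) = \sum_{|T| \le 2j} \ \sum_{\sigma = \pm1} \Bigl(\frac{1 + \sigma z_T}{2}\Bigr)^2 \bigl(\theta I + \sigma\,\widehat\Xi(T)\bigr).
\]
All the matrices $\theta I + \sigma\,\widehat\Xi(T)$ are semidefinite. Hence $(w\Theta')_y$ is a sum of squares of degree $2j$.

Collecting the selected variables in $P$ gives $P(x) = \widetilde P(x_y)(\chi'(x) \otimes I)$ for a matrix $\widetilde P$ of degree at most $i$. Thus $A(x) = \widetilde P(x_y)\Theta'(x)\widetilde P(x_y)^\T$, and $(wA)_y = \widetilde P\,(w\Theta')_y\,\widetilde P^\T$.
\end{proof}

We can now prove the lifting theorem.

\begin{thm}
\label{thmMain}
For all $0 < \eps \le 1$ and $c \ge 1$ there is an integer $L = L(\eps,c)$ with the following property. For every $n \ge 1$ and every $A : \Omega_{n,L} \to \PSD^d$ with $d \le 2^{cn}$, there are a pointer $y$ and a function $w : \Omega_{n,L} \to \R$ with $\E|w-1| \le 2^{-cn}$ such that $(wA)_y$ is a sum of squares of degree $\eps n$.
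\end{thm}
\begin{proof}
We choose constants, independent of $n$, in the following order:
\begin{itemize}
    \item $L_3$ with $L_3^{\eps/12} \ge 2^{7c+30}$;
    \item $0 < \alpha_2 \le \eps/3$ with $\binom{nL_3}{\le \alpha_2 n} \le 2^n$ for all $n$;
    \item $L_2$ with $L_2^{\alpha_2} \ge 8^{L_3} 2^{2c+6}$;
    \item $\alpha_1 > 0$ with $\binom{nL_3L_2}{\le \alpha_1 n} \le 2^n$ for all $n$;
    \item $L_1$ with $L_1^{\alpha_1} \ge 16^{L_3L_2}\, 2^{6c+2L_3+11}$.
\end{itemize}
Let $L := L_3L_2L_1$. View $A$ as a function on $\Omega_{nL_3L_2,L_1}$, and apply Proposition~\ref{propPolynomial} with $j = \alpha_1 n$ and $\eta = 2^{-cn-nL_3-2}$. We obtain a pointer $y^1$ and a weight $w_1$ such that $A_1 := (w_1A)_{y^1}$ is semidefinite and has degree at most $\alpha_1 n$.

View $A_1$ as a function on $\Omega_{nL_3,L_2}$, and apply Proposition~\ref{propSandwich} with $j = \alpha_2 n$. Here $D \le 2^n$ and $r \le 2^{(c+1)n}$. We obtain a pointer $y^2$ and a matrix $P$ of degree at most $\alpha_2 n$ such that $A_2 := (A_1)_{y^2}$ satisfies $PP^\T \preceq A_2 \preceq MPP^\T$ with $M \le 2^{(2c+9)n}$.

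View $A_2$ as a function on $\Omega_{n,L_3}$, and apply Proposition~\ref{propExact} with $j = \eps n/3$ and $\eta = 2^{-cn-1}$. Its hypothesis holds because $\rho \le 2^{(c+2)n}$, which gives $9 \cdot 8^n M^2\rho^2/\eta \le 2^{(7c+30)n}$. We obtain $y^3$ and $w_3$ such that $(w_3A_2)_{y^3}$ is a sum of squares of degree $\eps n$.

Let $y$ be the composition of the three pointers, and let $w(x) := w_1(x)\, w_3((x_{y^1})_{y^2})$. Then $(wA)_y = (w_3A_2)_{y^3}$. Since $\max|w_3| \le 2^{nL_3}\E|w_3| \le 2^{nL_3+1}$, we have
\[
    \E|w-1| \le 2^{nL_3+1}\,\E|w_1-1| + \E|w_3-1| \le 2^{-cn}. \qedhere
\]
\end{proof}

In terms of positive semidefinite rank, the theorem reads as follows. Note that no bound on $f$ is assumed.

\begin{cor}
Let $L = L(\eps,2)$ and $f : \{\pm1\}^n \to \R_{\ge 0}$. Suppose that $f(x_y) = \tr(X(x)Y(y))$ for all $x$ and $y$, with $X(x), Y(y) \in \PSD^d$ and $d \le 2^n$. Then there is a function $h$ with $\E|h-1| \le 4^{-n}$ such that $h$ and $hf$ are sums of squares of degree $\eps n$.
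\end{cor}
\begin{proof}
Apply Theorem~\ref{thmMain} to the block diagonal matrix $X \oplus 1$. Put $h := w_y$, and observe that $hf = \tr((wX)_y Y(y))$.
\end{proof}

For the applications we combine Theorems~\ref{thmBase} and~\ref{thmMain}.

\begin{cor}
\label{corFunctional}
Fix a base system as in Theorem~\ref{thmBase}, with $\gamma \le 1$, and let $L = L(\gamma/2,c)$. For every $A : \Omega_{n,L} \to \PSD^d$ with $d \le 2^{cn}$, there are a pointer $y$ and a linear functional $\Lambda$ on the real functions on $\Omega_{n,L}$ such that:
\begin{enumerate}
    \item[(i)] the matrix $\Lambda(A)$, formed entry by entry, is positive semidefinite;
    \item[(ii)] if $C \in \mathcal{C}$, and $\psi$ is an entry of $A$ that vanishes whenever $x_y$ satisfies the equation $z_C = b_C$, then $\Lambda(\psi) = 0$;
    \item[(iii)] $|\Lambda(\psi) - 1| \le 2^n(2^{-cn} + \E[1-\psi])$ for every $\psi$ with values in $[0,1]$.
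\end{enumerate}
\end{cor}
\begin{proof}
Take $y$ and $w$ from Theorem~\ref{thmMain}, and put $\Lambda(\psi) := \pE[(w\psi)_y]$. Then~(i) is immediate. In~(ii), the function $g := (w\psi)_y$ has degree at most $\gamma n$ and equals $g \cdot (1 - b_Cz_C)/2$, so $\pE[g] = 0$. For~(iii), use $|\pE[g]| \le 2^n\E|g|$ with $g = (w\psi - 1)_y$.
\end{proof}

\section{Applications}
\label{secApps}

Throughout this section the base system comes from Theorem~\ref{thmBase}, and $n$ is sufficiently large.

\subsection{Covering problems}
Let $S$ be the set~\eqref{eqS} for the $L$-lift with $L = L(\gamma/2,2)$. Since $L$ is a constant, $N = \Theta(n)$.

\begin{thm}
\label{thmCovering}
Every semidefinite relaxation $Q$ of $S$ of size at most $2^n$ contains a point $u$ with $u(I_y) = 0$ for some pointer $y$. In particular, $Q$ has infinite integrality gap, and every monotone semidefinite program for $S$ has size $2^{\Omega(N)}$.
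\end{thm}
\begin{proof}
Write $Q = \pi(\PSD^d \cap \mathcal{L})$. For $x \in \Omega_{n,L}$, let $u(x) \in S$ be the characteristic vector of the equations violated by $x$. Choose $X(x) \in \PSD^d \cap \mathcal{L}$ with $\pi(X(x)) = u(x)$. Apply Corollary~\ref{corFunctional} to $X \oplus \operatorname{diag}(u)$, which has order at most $2^{2n}$. By~(iii) we have $\Lambda(1) > 0$. The matrix $X^* := \Lambda(X)/\Lambda(1)$ is semidefinite by~(i), and it is an affine combination of the matrices $X(x)$. Hence $X^* \in \mathcal{L}$, and $Q$ contains $\pi(X^*) = \Lambda(u)/\Lambda(1)$. By~(ii), this point vanishes on $I_y$.

As $I_y$ is inconsistent, the cost vector $\one_{I_y}$ has minimum $0$ over $Q$ and minimum at least $1$ over $S$. The last statement follows as explained in Section~\ref{secMargin}.
\end{proof}

Thus no procedure that produces linear or semidefinite formulations can replace the monotone formula in~\cite{FHW} by an arbitrary polynomial-time membership algorithm. This remains so if it only has to satisfy the pitch-$1$ inequalities with an arbitrarily small positive right-hand side.

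\subsection{Constraint satisfaction with perfect completeness}
In the model of~\cite{LRS}, a relaxation of \textsc{Max-3Xor} on $m$ variables consists of a set $\PSD^d \cap \mathcal{L}$, a point $X(x)$ in it for each assignment $x$, and an affine function for each instance. At $X(x)$, this function must equal the fraction of equations satisfied by $x$.

Use the second part of Theorem~\ref{thmBase}, take $n := \lfloor m/L \rfloor$, and fix any remaining variables. In the proof of Theorem~\ref{thmCovering}, the affine function of the instance $I_y$ takes the value $1$ at $X^*$. Hence, for every $\delta > 0$, every relaxation of size $2^{o(m)}$ has value at least $1$ on some instance whose true optimum is at most $1/2 + \delta$.

\subsection{Monotone circuits}
The procedure of~\cite{FHW} turns lower bounds on extension complexity into lower bounds for monotone formulas. Because Theorem~\ref{thmCovering} allows any positive margin, it also applies to circuits. Given a monotone circuit for $S$ with $s$ gates, introduce a variable $g \in [0,1]$ for each gate. Require $g \le g_1$ and $g \le g_2$ for a conjunction of $g_1$ and $g_2$, require $g \le g_1 + g_2$ for a disjunction, and set the output to $1$. The projection to the inputs is a monotone relaxation of size $O(s+N)$ whose $0/1$-points form $S$. As a by-product we get $s = 2^{\Omega(N)}$, which may be compared with the bound $2^{N^{1/2-o(1)}}$ of~\cite{CKR}.

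\subsection{Lov\'asz--Schrijver proofs}
Let $P$ be a polyhedron given by affine inequalities $\ell \ge 0$. The set $N_+(P)$ of~\cite{LS} can be defined as follows. Consider the linear functionals $\mathcal{F}$ on polynomials of degree at most $2$, reduced modulo $v^2 = v$ for every variable $v$, such that
\[
    \mathcal{F}(1) = 1, \qquad \mathcal{F}(g^2) \ge 0, \qquad \mathcal{F}(v\ell) \ge 0, \qquad \mathcal{F}((1-v)\ell) \ge 0
\]
for all affine $g$, all variables $v$ and all defining inequalities $\ell \ge 0$. Then $N_+(P)$ consists of the points $(\mathcal{F}(v))_v$.

A \emph{refutation} of a system of clauses is a sequence of real affine inequalities $\ell_1 \ge 0, \dots, \ell_s \ge 0$, called \emph{lines}, with $\ell_s = -1$. Each line must be
\begin{enumerate}
    \item[(a)] a clause, written as an inequality, or a bound $v \ge 0$ or $1-v \ge 0$; or
    \item[(b)] valid for $N_+(P)$, where $P$ is defined by all earlier lines; or
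    \item[(c)] satisfied by all $0/1$-points that satisfy some two earlier lines.
\end{enumerate}
Rule~(b) includes nonnegative combinations and all Lov\'asz--Schrijver cuts. A Chv\'atal--Gomory cut or a split cut is obtained from at most two nonnegative combinations by rule~(c).

Let $L = L(\gamma/2,61)$, and consider the $3L$-lift of the base system. We introduce $0/1$-variables $\xi_{i,l}$ and $p_{i,l}$ for $i \in [n]$ and $l \in [3L]$, and we write $x_{i,l} = 1 - 2\xi_{i,l}$. The system $\mathcal{H}_n$ has a clause $\bigvee_l p_{i,l}$ for each $i$. For each lifted equation, it also has the $2^{k-1}$ clauses expressing
\[
    \bigwedge_{i \in C} p_{i,l_i} \ \Longrightarrow \ \prod_{i \in C} x_{i,l_i} = b_C.
\]
This system is unsatisfiable. It has $\Theta(n)$ variables and $\Theta(n)$ clauses of constant width.

\begin{thm}
\label{thmLS}
Every refutation of $\mathcal{H}_n$ has more than $2^n$ lines.
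\end{thm}
\begin{proof}
Suppose that $s \le 2^n$. Write $\ell_t = a_t(x) + b_t(p)$, where $a_t$ is linear, and let $\Omega := \Omega_{n,3L}$. Put $K := 2^{8n+8}$, which divides $|\Omega|$. For each $t$, sort $\Omega$ by increasing value of $a_t$, breaking ties arbitrarily, and cut it into $K$ consecutive \emph{levels} of equal size. Let $D_{t,h}$ be the union of the first $h$ levels, with $D_{t,0} := \emptyset$ and $D_{t,K+1} := \Omega$. For $h \in [K]$, let $\theta_{t,h}$ be the maximum of $a_t$ on $D_{t,h}$.

We first discard a few tables for each line. View $\Omega$ as $\Omega_{nL,3}$, and let $y^0$ be a random pointer for it. If $f$ is the characteristic function of a level, then the Bonami--Beckner inequality~\cite[Chapter~9]{ODonnell} gives
\[
    \E_{y^0}\E_z\, f_{y^0}(z)^2 \le \sum_T 3^{-|T|}\widehat f(T)^2 \le (\E|f|^{4/3})^{3/2} = K^{-3/2}.
\]
Sum this over the $K$ levels of line $t$. It follows that the largest fraction of a random fiber occupied by one level of that line has expectation at most $K^{-1/4}$. Fix $y^0$ such that the sum of these expectations over all $t$ is at most $sK^{-1/4} \le 2^{-n-2}$.

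Let $X_0 := \Omega$. To obtain $X_t$ from $X_{t-1}$, remove from each fiber of $y^0$ the lowest level of line $t$ that still occurs in it. Then $X_s$ misses at most a fraction $2^{-n-2}$ of $\Omega$. Moreover, every fiber that meets $X_t \cap D_{t,h+1}$ also meets $X_{t-1} \cap D_{t,h}$. Hence, for $0 \le h \le K$,
\begin{equation}
    \label{eqDominate}
    |\Omega| \cdot (\one_{X_{t-1} \cap D_{t,h}})_{y^0} - (\one_{X_t \cap D_{t,h+1}})_{y^0} \ge 0.
\end{equation}

Next we construct a functional. There are at most $2^{10n}$ sets of the form $X_t$, $D_{t,h}$ or $\{x : x_{i,l} = 1\}$. Let $\mathcal{E}$ consist of all Boolean combinations of at most five of them. Let $m(x)$ be the vector with entries $1$ and all $x_{i,l}$. Form the block diagonal matrix $A(x)$ with blocks $\one_E\, mm^\T$ and $\one_E|a_t - \theta_{t,h}|$, for all $E \in \mathcal{E}$, $t \in [s]$ and $h \in [K]$. Append the functions~\eqref{eqDominate} to $A_{y^0}$ as further diagonal entries. The result is a semidefinite function on $\Omega_{n,L}$ of order at most $2^{61n}$.

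Corollary~\ref{corFunctional} gives a pointer and a functional $\Lambda_0$. Let $y \in [3L]^n$ be the composition of this pointer with $y^0$, and put $\Lambda(\psi) := \Lambda_0(\psi_{y^0})$. Call $E \in \mathcal{E}$ \emph{null} if $\Lambda(\one_E) = 0$. We have the following properties.
\begin{enumerate}
    \item For $E \in \mathcal{E}$ we have $\Lambda(\one_E\, mm^\T) \succeq 0$ and $\Lambda(\one_E|a_t - \theta_{t,h}|) \ge 0$. The diagonal entries of the first matrix all equal $\Lambda(\one_E)$. So if $E$ is null, then $\Lambda(\one_E\, g) = 0$ for all affine $g$.
    \item If $X_{t-1} \cap D_{t,h}$ is null, then so is $X_t \cap D_{t,h+1}$.
    \item If $E \in \mathcal{E}$, and some base equation is violated by $x_y$ for all $x \in E$, then $E$ is null.
    \item $\Lambda(\one_{X_s}) \ge 1 - 2^n(2^{-61n} + 2^{-n-2}) > 0$.
\end{enumerate}

Now fix $p_{i,l} := 1$ if $l = y_i$, and $p_{i,l} := 0$ otherwise. Each $b_t$ becomes a constant. Let $h_t$ be the largest $h$ with $\theta_{t,h} + b_t < 0$, or $0$ if there is none. Put $D_t^- := D_{t,h_t}$ and $D_t^+ := D_{t,h_t+1}$. On $D_t^-$, the function $-\ell_t$ is the sum of $|a_t - \theta_{t,h_t}|$ and a positive constant. Outside $D_t^+$, the function $\ell_t$ is the sum of $|a_t - \theta_{t,h_t+1}|$ and a nonnegative constant.

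We show by induction that $X_t \cap D_t^+$ is null for every $t$. For $t = s$ we have $D_s^+ = \Omega$, so this contradicts~(4). By~(2), it suffices to prove that $E := X_{t-1} \cap D_t^-$ is null. We may assume $E \ne \emptyset$.

Suppose that line $t$ is of type~(a). As it is violated on $E$, it is a clause belonging to an equation of $I_y$. Hence~(3) applies.

For the other two rules we use one observation. Let $r < t$, and let $E'$ be the intersection of $E$ with at most one set of the form $\{x : x_{i,l} = \pm1\}$. Then $E' \cap D_r^+$ is contained in the null set $X_r \cap D_r^+$, and the difference of these two sets belongs to $\mathcal{E}$. By~(1), the set $E' \cap D_r^+$ is null.

If line $t$ follows from lines $r$ and $r'$ by rule~(c), then $E \subseteq D_r^+ \cup D_{r'}^+$. Therefore
\[
    0 \le \Lambda(\one_E) = \Lambda(\one_{E \cap D_r^+}) + \Lambda(\one_{E \cap D_{r'}^+}) - \Lambda(\one_{E \cap D_r^+ \cap D_{r'}^+}) \le 0.
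\]

Finally, let line $t$ be of type~(b), and suppose that $\Lambda(\one_E) > 0$. Define $\mathcal{F}(g) := \Lambda(\one_E\, g)/\Lambda(\one_E)$, with $p$ fixed as above. By~(1), $\mathcal{F}$ is nonnegative on squares of affine functions. Let $r < t$, and let $E'$ be the part of $E$ on which a given literal $v$ or $1-v$ equals $1$. By the observation and~(1),
\[
    \Lambda(\one_{E'}\,\ell_r) = \Lambda(\one_{E' \cap D_r^+}\,\ell_r) + \Lambda(\one_{E' \setminus D_r^+}\,\ell_r) \ge 0,
\]
since the first term is zero and the second is nonnegative. Thus $\mathcal{F}$ defines a point of $N_+(P)$, and $\mathcal{F}(\ell_t) \ge 0$. But~(1) and the form of $\ell_t$ on $D_t^-$ give $\mathcal{F}(\ell_t) < 0$. This contradiction shows that $E$ is null.
\end{proof}

\section{Concluding remarks}

We have shown that, on lifted instances, a semidefinite program of size $2^n$ is simulated exactly by sums of squares of degree $\eps n$. As a result, neither extreme coefficients nor long chains of Lov\'asz--Schrijver cuts can imitate Gaussian elimination over $\mathbb{F}_2$. The bounds are optimal up to the constant in the exponent. That constant is extremely small, because each of the three pointer ranges in Theorem~\ref{thmMain} is exponential in the one chosen before it.

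Several questions remain.
\begin{enumerate}
    \item Does every monotone semidefinite program for the existence of a perfect matching have exponential size? The bound of~\cite{OpenAI} covers every fixed positive margin, but the odd-cut inequalities do not have the pointer structure used here.

    \item Is there a version of Theorem~\ref{thmMain} with constant $L$ and degree $O(\log d)$ when $d$ is subexponential? Our proof freely loses factors $2^{O(n)}$.

    \item Do random unsatisfiable $3$-CNF formulas with a linear number of clauses require exponentially long Lov\'asz--Schrijver refutations?

    \item Is there an explicit set of constant notch whose convex hull has superpolynomial extension complexity? As observed in~\cite{FHW}, this would give lower bounds for general Boolean formulas. Our method depends on monotonicity and does not address it.
\end{enumerate}

\end{document}
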